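\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{obs}[thm]{Observation}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\sg}{\sigma}
\newcommand{\e}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[The Jacobi--Perron invariant density]{Smale fibers of the Jacobi--Perron algorithm and the differential transcendence of its invariant density}
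\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the skew product formed by the Jacobi--Perron algorithm and its transposed matrices, in every dimension $d\ge2$. Its fiber measures give a negative answer to the old problem of finding a closed formula for the invariant density of the algorithm. We prove that on almost every line the density satisfies no algebraic differential equation and has a natural boundary. It also satisfies no linear partial differential equation with coefficients analytic on $\R^d$. We show that the fibers have zero Lebesgue measure, so the usual geometric model of the natural extension does not exist. As an application, Galois' description of purely periodic continued fractions has no analogue for this algorithm.
\end{abstract}

\maketitle

\textbf{Keywords:} Jacobi--Perron algorithm, Gauss measure, skew products, conditional measures, natural extensions, differential transcendence, natural boundaries.

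\tableofcontents

\section{Introduction}

We investigate the invariant density of the Jacobi--Perron map \cite{J}, \cite{P},
$$
T(x_1,\ldots,x_d)=\Big(\Big\{\frac{x_2}{x_1}\Big\},\ldots,\Big\{\frac{x_d}{x_1}\Big\},\Big\{\frac1{x_1}\Big\}\Big),\qquad x\in(0,1)^d .
$$
For $d=1$ this is the continued fraction map, whose density $1/((1+x)\log2)$ was found by Gauss. For $d\ge2$, Schweiger proved that there is a unique invariant probability density $\rho$ (see \cite{S1}). The problem of finding a formula for $\rho$ is as old as this metric theory, and it has remained open in every dimension $d\ge 2$; for background see \cite{BW}, \cite{S2}, \cite{BDK}. The density is known to be piecewise analytic (Mayer \cite{Ma}, Broise \cite{Br}), but we know of no earlier result that excludes even an algebraic formula. By contrast, the densities of the Brun and Selmer algorithms are rational functions (\cite{AN}, \cite{S2}).

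Our aim is to prove that \emph{there is no such formula}, in a sense made precise below. We start from the idea of Mihailescu and Urba\'nski \cite{MU}, which is to lift a countable-to-one map to a skew product with contracting fibers over a countable shift, and to estimate the conditional measures of small sets in the fibers. In \cite{MU} the fiber maps are conformal and satisfy an open set condition, and the measures of balls give a dimension formula. Our fiber maps are not conformal and their images overlap, so the theorems of \cite{MU} do not apply. We estimate instead the measures of thin slabs around hyperplanes, and turn these estimates into information about the density in the base.

In Section \ref{skew} we define the skew product. In Section \ref{cond} we show that, on each of the $d!$ simplices $\sg$ into which the hyperplanes $x_i=x_j$ cut the cube,
$$
\rho(x)=\int\frac{d\nu_\sg(y)}{(1+x\cdot y)^{d+1}},
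$$
where $\nu_\sg$ is a positive measure on the fiber. Explicit densities are usually found by showing that such a fiber measure is Lebesgue measure on a suitable domain. This is the method of \cite{NIT} and \cite{AN}, developed further in \cite{AL}, \cite{AS}; see also the recent work \cite{Si}. In Theorem \ref{null} we prove that it cannot succeed here, because the fibers are null sets.

Section \ref{vol} contains the two estimates on which everything else rests. The mass of $\nu_\sg$ within distance $\e$ of the origin is asymptotically proportional to $\e$. The mass within distance $\e$ of a certain hyperplane is at least of order $\e\log(1/\e)$. Since the fiber measures are positive, the second estimate passes to all images of this hyperplane without cancellation. Theorem \ref{dense} shows that these images approximate every hyperplane meeting the fiber.

The main results are in Sections \ref{trans} and \ref{natural}. In Theorem \ref{hyper} we prove that the restriction of $\rho$ to almost every line \emph{satisfies no algebraic differential equation}. The proof extracts derivatives of $\log\Gamma$ from the behavior of $\rho$ at infinity and applies H\"older's theorem \cite{Ho}. In Theorem \ref{boundary} we find the full analytic continuation of $\rho$ along almost every line. The part of the real line outside the cone
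\begin{equation}\label{Pi}
\Pi=\{x\in\R^d:\ 1+x_j+x_{j+1}+\cdots+x_d>0\ \text{ for }1\le j\le d\}
\end{equation}
is a \emph{natural boundary}. In Theorem \ref{pde} we exclude all linear partial differential equations with coefficients analytic on $\R^d$.

The words ``closed formula'' have no single meaning, and Corollary \ref{noformula} covers two broad ones. The first allows all differentially algebraic functions, among them the algebraic, elementary, polylogarithmic, hypergeometric, elliptic and modular ones. The second allows all meromorphic functions on $\C$, such as $\Gamma$ and $\zeta$, combined by algebraic operations, compositions and quadratures. We make no claim about expressions outside these two classes, such as general infinite series.

Finally, in Section \ref{galois} we apply the results on fibers to periodic expansions. We show that in every real number field of degree $d+1$, the bases whose expansion is periodic from a given step on form a nowhere dense set in the space of conjugates.

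Other aspects of the products of Jacobi--Perron matrices, in particular their Lyapunov exponents and the quality of the approximations, are studied in \cite{L}, \cite{BG}, \cite{BST}.

\section{The Jacobi--Perron Skew Product}\label{skew}

Throughout, $d\ge2$, $D=d+1$ and $X=(0,1)^d$. For $x\in\R^d$ we write $\bar x=(x,1)\in\R^D$, and in this way we regard $\R^d$ as a subset of the real projective space $\PP^d$. Let $X_0$ be the set of $x\in X$ for which the coordinates of $\bar x$ are linearly independent over $\Q$. It has full measure, and $T(X_0)\subset X_0$. We need one result from the metric theory.

\begin{thm}[Schweiger \cite{S1}, \cite{S2}]\label{schw}
The map $T$ preserves an ergodic probability measure $\rho(x)\,dx$ which is equivalent to Lebesgue measure on $X$.
\end{thm}

In particular $\rho$ is the only invariant probability density. The set of \emph{digits} is
$$
\cA=\{a\in\Z^d:\ a_d\ge1,\ \ 0\le a_i\le a_d\text{ for all }i\}.
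$$
The digit of $x\in X$ is $a(x)=(\lfloor x_2/x_1\rfloor,\ldots,\lfloor x_d/x_1\rfloor,\lfloor 1/x_1\rfloor)$. To $a\in\cA$ we attach the matrix $M_a$, of determinant $\pm1$, and its transpose:
\begin{align*}
M_a\xi&=(\xi_D,\ \xi_1+a_1\xi_D,\ \ldots,\ \xi_d+a_d\xi_D),\\
M_a^t\eta&=(\eta_2,\ \ldots,\ \eta_D,\ \eta_1+a_1\eta_2+\cdots+a_d\eta_D).
\end{align*}
They induce the projective maps
$$
\phi_a(x)=\frac{(1,a_1+x_1,\ldots,a_{d-1}+x_{d-1})}{a_d+x_d},\qquad
g_a(y)=\frac{(y_2,\ldots,y_d,1)}{\ell_a(y)},
$$
where $\ell_a(y)=y_1+a_1y_2+\cdots+a_{d-1}y_d+a_d$. Their Jacobians have absolute values $|a_d+x_d|^{-D}$ and $|\ell_a(y)|^{-D}$. The $T$-preimages of $x\in X$ are those points $\phi_a(x)$ which lie in $X$. Put $k(x,y)=(1+x\cdot y)^{-D}$. The identity $M_a\bar x\cdot\bar y=\bar x\cdot M_a^t\bar y$ gives
\begin{equation}\label{dual}
(a_d+x_d)^{-D}\,k(\phi_a(x),y)=\ell_a(y)^{-D}\,k(x,g_a(y)).
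\end{equation}

\begin{dfn}
The Jacobi--Perron skew product is the map
$$
F:X_0\times\PP^d\to X_0\times\PP^d,\qquad F(x,y)=(T(x),g_{a(x)}(y)).
$$
\end{dfn}

Let $\Sigma$ be the set of the $d!$ open simplices into which the hyperplanes $x_i=x_j$ cut $X$. The \emph{pattern} of a digit $a$ is the list of equalities and inequalities among $0,a_1,\ldots,a_d$. For $x\in\sg\in\Sigma$, the numbers $1,a_1+x_1,\ldots,a_d+x_d$ are distinct, and their order depends only on $\sg$ and on the pattern of $a$. This proves the following.

\begin{obs}\label{markov}
Either $\phi_a(\sg)$ is disjoint from $X$, or it lies in a single simplex, denoted by $a\sg$. Both the alternative and the simplex $a\sg$ depend only on $\sg$ and on the pattern of $a$.
\end{obs}

Let $\cA(\sg)$ be the set of digits for which the second case occurs. Drawing an edge from $a\sg$ to $\sg$ for each $a\in\cA(\sg)$, we obtain the countable shift which codes $T$. A word $w=a^1\ldots a^n$ \emph{ends at} $\sg$ if $w\sg:=a^1(\cdots(a^n\sg))$ is defined. For any word we put $g_w=g_{a^n}\circ\cdots\circ g_{a^1}$.

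A digit is \emph{full} if $a_i<a_d$ for all $i<d$. Full digits belong to every $\cA(\sg)$, and exactly $b^{d-1}$ of them have $a_d=b$. We write $[b]$ for the full digit $(0,\ldots,0,b)$.

Let $K=\{y\in\R^d:0\le y_1\le\cdots\le y_d\le1\}$ and $\one=(1,\ldots,1)\in K$. For all $a\in\cA$,
\begin{equation}\label{basic}
a_d\le\ell_a\le Da_d\ \text{ on }K,\qquad g_a(K)\subset K\cap[0,1/a_d]^d .
\end{equation}
The next lemma says that the fibers contract. Its proof is the averaging argument behind Perron's convergence theorem \cite{P}.

\begin{lem}\label{contract}
{\rm(a)} As $n\to\infty$, $\diam g_w(K)\to0$ uniformly over all words $w$ of length $n$.

{\rm(b)} Let $x\in X_0$, let $w_n$ be the word of its first $n$ digits, and let $y\in\PP^d$ be represented by a vector $\eta$ with $\bar x\cdot\eta\ne0$. Then $g_{w_n}(y)\in\R^d$ for large $n$, and $g_{w_n}(y)-g_{w_n}(\one)\to0$.
\end{lem}

\begin{proof}
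Given digits $a^1,a^2,\ldots$ and $\eta\in\R^D$, define a sequence $(v_j)_{j\ge-d}$ by
$$
M_{a^n}^t\cdots M_{a^1}^t\eta=(v_{n-d},\ldots,v_n).
$$
Let $(q_j)$ be the sequence obtained from $\eta=\bar\one$. It is positive and nondecreasing. Put $r_j=v_j/q_j$, and let $I_n$ be the convex hull of $r_{n-d},\ldots,r_n$.

The number $r_{n+1}$ is a convex combination of $r_{n-d},\ldots,r_n$, in which $r_n$ has weight $a^{n+1}_dq_n/q_{n+1}\ge1/D$. Hence the intervals $I_n$ are nested, and
\begin{equation}\label{nested}
I_{n+d}\subset D^{-d}r_n+(1-D^{-d})I_n .
\end{equation}
So their lengths decrease at a uniform exponential rate. If $\eta$ represents $y$ and $w=a^1\ldots a^n$, then each coordinate of $g_w(y)$ is the corresponding coordinate of $g_w(\one)\in K$, multiplied by a ratio $r_j/r_n$ with $r_j,r_n\in I_n$. It therefore suffices to keep $I_n$ away from $0$.

If $\eta=\bar y$ with $y\in K$, then $I_0\subset[0,1]$ and $r_0=1$. By \eqref{nested}, $I_n\subset[D^{-d},1]$ for $n\ge d$, which proves (a). In case (b), the ratio
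$$
\frac{\overline{T^n(x)}\cdot(v_{n-d},\ldots,v_n)}{\overline{T^n(x)}\cdot(q_{n-d},\ldots,q_n)}
$$
belongs to $I_n$ and does not depend on $n$. It is nonzero for $n=0$, so the intervals shrink to a nonzero point.
\end{proof}

\section{Conditional Measures on Fibers}\label{cond}

We now express the density in the base through measures on the fibers.

\begin{thm}[Fiber representation of the density]\label{rep}
There are nonzero finite positive measures $\nu_\sg$ on $K$, $\sg\in\Sigma$, such that
\begin{equation}\label{fix}
\nu_\sg=\sum_{a\in\cA(\sg)}(g_a)_*\big(\ell_a^{-D}\,\nu_{a\sg}\big),
\end{equation}
and such that $\rho$ coincides almost everywhere on $\sg$ with
\begin{equation}\label{rho}
\rho_\sg(x):=\int_K\frac{d\nu_\sg(y)}{(1+x\cdot y)^{D}} .
\end{equation}
\end{thm}

\begin{proof}
For a family $\nu=(\nu_\sg)$ of finite positive measures on $K$, let $h_\nu$ be the function equal to $\int k(x,y)\,d\nu_\sg(y)$ on each $\sg$. Let $\mathcal R\nu$ be the family given by the right side of \eqref{fix}. Since
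\begin{equation}\label{summable}
\sum_{a\in\cA}a_d^{-D}=\sum_{b\ge1}(b+1)^{d-1}b^{-d-1}<\infty,
\end{equation}
the operator $\mathcal R$ is well defined and weak$^*$ continuous. By \eqref{dual}, for $x\in\sg$,
$$
h_{\mathcal R\nu}(x)=\sum_{a\in\cA(\sg)}(a_d+x_d)^{-D}h_\nu(\phi_a(x)).
$$
Thus $h_{\mathcal R\nu}\,dx$ is the image of $h_\nu\,dx$ under $T$. Because $D^{-D}\le k\le1$ on $X\times K$, the families with $\int_Xh_\nu\,dx=1$ form a nonempty compact convex set, and $\mathcal R$ preserves it. The Schauder--Tychonoff theorem gives a fixed point $\nu$. By Theorem \ref{schw} we have $h_\nu=\rho>0$ almost everywhere, so no $\nu_\sg$ is zero.
\end{proof}

By \eqref{dual} and \eqref{fix}, the measure equal to $k(x,y)\,dx\,d\nu_\sg(y)$ over each $\sg$ is an $F$-invariant lift of $\rho\,dx$. Its conditional measure over $x\in\sg$ is $k(x,\cdot)\nu_\sg/\rho_\sg(x)$.

The vertices of $K$ are the points $p_j=(0,\ldots,0,1,\ldots,1)$ with $j$ ones, $0\le j\le d$. Hence the cone $\Pi$ of \eqref{Pi} consists of the $x$ for which $1+x\cdot y>0$ on $K$. Formula \eqref{rho} defines $\rho_\sg$ as a real-analytic function on all of $\Pi$.

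Following the terminology of \cite{MU}, we call $Y_\sg:=\supp\nu_\sg$ the (closed) \emph{Smale fibers}. We put $Y=\bigcup_\sg Y_\sg$. From \eqref{fix} and \eqref{basic},
\begin{equation}\label{fibers}
Y_\sg=\{0\}\cup\bigcup_{a\in\cA(\sg)}g_a(Y_{a\sg}).
\end{equation}
Iterating this equality and using Lemma \ref{contract}, we get the following.

\begin{obs}\label{attract}
{\rm(a)} The points $g_w(0)$, where $w$ ends at $\sg$, form a dense subset of $Y_\sg$.

{\rm(b)} Under the assumptions of Lemma \ref{contract}(b), $\dist(g_{w_n}(y),Y)\to0$.
\end{obs}

For (b), note that $w_n$ ends at the simplex containing $T^n(x)$, so $g_{w_n}(K)$ meets $Y$.

\section{Geometry of the Smale Fibers}\label{geom}

We first prove that the fibers are small in measure. The first step of the proof, which gets injectivity from surjectivity and preservation of volume, is as in \cite{AS}.

\begin{thm}[The fibers are null]\label{null}
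We have $\Leb(Y)=0$. Consequently $F$ has no invariant probability measure which is absolutely continuous on $X\times\PP^d$.
\end{thm}

\begin{proof}
Let $m=k(x,y)\,dx\,dy$ on $X\times K$. Up to a null set, the sets $\phi_a(\sg)\times Y_{a\sg}$, for $\sg\in\Sigma$ and $a\in\cA(\sg)$, partition $\bigcup_\sg\sg\times Y_\sg$. By \eqref{dual} and a change of variables, such a set has the same $m$-measure as $\sg\times g_a(Y_{a\sg})$. Therefore
$$
\sum_\sg\sum_{a\in\cA(\sg)}m\big(\sg\times g_a(Y_{a\sg})\big)=\sum_\sg m(\sg\times Y_\sg)<\infty .
$$
Comparing with \eqref{fibers}, we see that for fixed $\sg$ the sets $g_a(Y_{a\sg})$ are pairwise disjoint up to Lebesgue null sets.

Let $\lambda=\min_\sg\Leb(Y_\sg)$. Using the full digits with $a_d\ge B$ and \eqref{basic}, we get
$$
B^{-d}\ \ge\ \sum_{b\ge B}b^{d-1}(Db)^{-D}\lambda\ \ge\ D^{-D}\lambda B^{-1}
$$
for every integer $B\ge1$. As $d\ge2$, this forces $\lambda=0$. Now let $V$ be the union of the simplices $\sg$ with $\Leb(Y_\sg)>0$. By \eqref{fibers}, $T(V\cap X_0)\subset V$. Since $V$ omits a simplex, ergodicity shows that $V$ is empty. Hence $\Leb(Y)=0$.

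Let $m'$ be an absolutely continuous $F$-invariant probability measure. Observation \ref{attract}(b) applies to $m'$-almost every $(x,y)$. By invariance and dominated convergence, the distance in $\PP^d$ from $y$ to $Y$ has $m'$-integral zero. So $m'$ is carried by the null set $X\times Y$, which is absurd.
\end{proof}

On the other hand, the fibers are large both topologically and analytically. The first statement below is proved by Hata's argument \cite{Ha}.

\begin{prop}\label{large}
There is a compact connected set $Z\subset\bigcap_\sg Y_\sg$ containing all the vertices of $K$. A germ of an analytic function at $p_1$ which vanishes on $Z$ is zero.
\end{prop}

\begin{proof}
Put $K_0=K$ and $K_{n+1}=\{0\}\cup\bigcup_{a\text{ full}}g_a(K_n)$. By \eqref{basic} these sets are compact and decreasing. Since $p_0=0$ and $g_{[1]}(p_j)=p_{j+1}$ for $j<d$, each $K_n$ contains all the vertices. With $|a|=a_1+\cdots+a_d$, we have
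$$
g_a(p_{d-1})=\frac{\one}{|a|},\qquad g_a(p_d)=\frac{\one}{|a|+1},
$$
and $|a|$ takes every positive integer value on full digits. So if $K_n$ is connected, then the union of the sets $g_a(K_n)$ is connected, and so is its closure $K_{n+1}$. Hence $Z=\bigcap_nK_n$ is compact and connected, and $g_a(Z)\subset Z$ for full $a$.

A point of $K_n$ either equals some $g_w(0)$, or lies in some $g_w(K)$ with $w$ of length $n$, where $w$ consists of full digits. By Observation \ref{attract}(a) and Lemma \ref{contract}(a), $Z\subset Y_\sg$ for every $\sg$.

For positive integers $b_i$ and $t_i=1/b_i$, the set $Z$ contains
$$
g_{[b_d]}\circ\cdots\circ g_{[b_1]}(0)=(t_1t_2\cdots t_d,\ t_2\cdots t_d,\ \ldots,\ t_d)=:\pi(t).
$$
Let $h$ be a germ at $p_1=g_{[1]}(0)$ vanishing on $Z$. Then $h\circ g_{[1]}\circ\pi$ vanishes on a product of $d$ sequences accumulating at $0$, so it vanishes near $0$. Since $g_{[1]}\circ\pi$ is a local diffeomorphism wherever all the $t_i$ are positive, $h=0$.
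\end{proof}

\section{Volume Lemmas}\label{vol}

We begin with the mass near the origin. Note that $y_d=\max_i|y_i|$ on $K$.

\begin{lem}\label{tail}
There are constants $C$ and $\kappa_\sg>0$ such that $\nu_\sg\{y_d\le\e\}\le C\e$ for all $\e>0$, and
$$
\lim_{\e\to0}\e^{-1}\nu_\sg\{y_d\le\e\}=\kappa_\sg .
$$
\end{lem}

\begin{proof}
Let $\chi(t)=t^{-D}$ for $t\ge1$, and $\chi(t)=0$ for $t<1$. By \eqref{fix},
\begin{equation}\label{riemann}
\e^{-1}\nu_\sg\{y_d\le\e\}=\sum_{a\in\cA(\sg)}\e^d\int\chi(\e\ell_a(y))\,d\nu_{a\sg}(y).
\end{equation}
By \eqref{basic}, $\e^d\chi(\e\ell_a(y))$ is at most $\e^{-1}a_d^{-D}$, and it vanishes unless $a_d\ge1/(D\e)$. There are $O(b^{d-1})$ digits with $a_d=b$. So $\sum_a\e^d\chi(\e\ell_a(y))$ is bounded uniformly in $\e$ and $y$, which gives $C$. Likewise, the digits with $a_d\ge A/\e$ contribute $O(1/A)$.

Only $O(b^{d-2})$ digits with $a_d=b$ have a pattern containing an equality, and together such digits contribute $O(\e)$. Each remaining pattern defines an open cone $V\subset\R^d$. Its lattice points are full digits, and $a\sg$ is constant on them by Observation \ref{markov}. For fixed $y$ we have the convergence of Riemann sums
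$$
\sum_{a\in V\cap\Z^d}\e^d\chi(\e\ell_a(y))\longrightarrow\int_V\chi(\alpha_1y_2+\cdots+\alpha_{d-1}y_d+\alpha_d)\,d\alpha\in(0,\infty).
$$
Dominated convergence in \eqref{riemann} completes the proof.
\end{proof}

We pass to neighborhoods of hyperplanes. A \emph{flag} is a pair $(y,\xi)\in K\times\PP^d$ with $\xi\cdot\bar y=0$. We use the same letter for a point of $\PP^d$ and a vector representing it.

\begin{dfn}
A flag $(y,\xi)$ is heavy for a measure $\nu$ on $K$ if, for every neighborhood $U$ of $y$,
$$
\lim_{\e\to0}\e^{-1}\nu\{z\in U:|\xi\cdot\bar z|\le\e\}=\infty .
$$
\end{dfn}

A digit $a$ acts continuously on flags by $(y,\xi)\mapsto(g_a(y),M_a^{-1}\xi)$. We have
$$
M_a^{-1}\xi\cdot\overline{g_a(z)}=\frac{\xi\cdot\bar z}{\ell_a(z)},\qquad \nu_\sg\ge(Da_d)^{-D}(g_a)_*\nu_{a\sg}\quad\text{for }a\in\cA(\sg).
$$
Since $\ell_a\ge1$ on $K$, this gives the following.

\begin{obs}\label{push}
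If $a\in\cA(\sg)$, then $a$ sends flags heavy for $\nu_{a\sg}$ to flags heavy for $\nu_\sg$.
\end{obs}

\begin{lem}\label{first}
The flag $(0,e_1)$, where $e_1=(1,0,\ldots,0)$, is heavy for every $\nu_\sg$.
\end{lem}

\begin{proof}
Let $w$ be a word of $d$ full digits, with last entries $b_1,\ldots,b_d$. In the notation of the proof of Lemma \ref{contract}, the first coordinate of $g_w(y)$, for $y\in K$, is $v_0/v_d$, and $v_j\ge b_jv_{j-1}$. So on $g_w(K)$ we have $z_1\le(b_1\cdots b_d)^{-1}$ and $z_d\le1/b_d$. Iterate \eqref{fix} $d$ times and count the full digits. For a constant $c>0$ and any integer $B\ge1$, we get
$$
\nu_\sg\{z_1\le\e,\ z_d\le1/B\}\ge c\sum_{b_1\cdots b_d\ge1/\e,\ b_d\ge B}(b_1\cdots b_d)^{-2}.
$$
As $d\ge2$, the variables $b_1$ and $b_d$ are distinct. Put all the others equal to $1$, and use that $\sum_{n\ge t}n^{-2}\ge1/(2t)$ for $t\ge1$. The right side is then at least
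$$
c\sum_{B\le b\le1/\e}b^{-2}\cdot\frac{b\e}2=\frac{c\,\e}2\sum_{B\le b\le1/\e}\frac1b ,
$$
and the last sum tends to infinity as $\e\to0$.
\end{proof}

\begin{thm}[Density of heavy flags]\label{dense}
Every flag $(y,\xi)$ with $y\in Y_\sg$ is a limit of flags which are heavy for $\nu_\sg$.
\end{thm}

\begin{proof}
Let $\cH$ be the closure of the set of flags which are heavy for all the measures $\nu_\sg$. By Observation \ref{push}, full digits preserve $\cH$. By Lemma \ref{first}, for full $a$ the set $\cH$ contains the image of $(0,e_1)$, namely $\big(g_a(0),(-a_1,\ldots,-a_d,1)\big)$. Letting $a_d\to\infty$, we obtain
\begin{equation}\label{cone}
\big(0,(\zeta_1,\ldots,\zeta_d,0)\big)\in\cH\quad\text{whenever }0<\zeta_i<\zeta_d\text{ for all }i<d.
\end{equation}

We claim that $\cH$ contains all the flags at $0$. Since $\cH$ is closed, it is enough to treat $\xi=(\xi_1,\ldots,\xi_d,0)$ with $\xi_1\ne0$, and we normalize so that $\xi_1=-D$. For a large integer $b$ define
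$$
z_{d-1}=1,\qquad z_j=\frac{z_{j+1}-\xi_{d-j}}b\quad(j=d-2,\ldots,0),\qquad \xi^b=(\xi_1,\ldots,\xi_d,z_0).
$$
Then $z_0,\ldots,z_{d-2}=O(1/b)$, so $\xi^b\to\xi$ as $b\to\infty$. By induction on $j\le d-1$,
$$
M_{[b]}^{\,j}\,\xi^b=(z_{j-1},\ldots,z_0,\xi_1,\ldots,\xi_{d-j},z_j).
$$
With the full digit $c=(2,3,\ldots,D)$, we therefore have
$$
\zeta:=M_cM_{[b]}^{\,d-1}\xi^b=(1,\ 2+z_{d-2},\ \ldots,\ d+z_0,\ 0).
$$
For large $b$, the flag $(0,\zeta)$ lies in $\cH$ by \eqref{cone}. Apply to it the digit $c$, and then $d-1$ times the digit $[b]$. We get a flag $(y^b,\xi^b)\in\cH$ with $y^b\in[0,1/b]^d$. Letting $b\to\infty$ proves the claim.

A word $w$ maps the set of flags at $0$ onto the set of flags at $g_w(0)$. So by the claim and Observation \ref{push}, the theorem holds for $y=g_w(0)$ whenever $w$ ends at $\sg$. These points are dense in $Y_\sg$, and the general case follows by translating hyperplanes.
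\end{proof}

Call $x\in\R^d$ a \emph{heavy point} for $\sg$ if some flag $(y,\bar x)$ is heavy for $\nu_\sg$.

\begin{cor}\label{points}
Every $x\in\R^d\setminus\Pi$ is a limit of heavy points for $\sg$.
\end{cor}

\begin{proof}
The function $y\mapsto1+x\cdot y$ is positive at $0$ and nonpositive at some vertex of $K$. By Proposition \ref{large} it vanishes at a point $y\in Y_\sg$. Apply Theorem \ref{dense} to $(y,\bar x)$.
\end{proof}

\section{Differential Transcendence}\label{trans}

Fix $\sg\in\Sigma$. For $x\in\Pi$ and $u\in\R^d$, consider the restriction of the density to a line,
\begin{equation}\label{line}
f_{x,u}(s)=\rho_\sg(x+su)=\int\frac{d\nu_\sg(y)}{(1+x\cdot y+s\,u\cdot y)^D}.
\end{equation}

An analytic function $f(s)$ is \emph{differentially algebraic} if $P(s,f,f',\ldots,f^{(n)})=0$ for some nonzero complex polynomial $P$. Equivalently, $f$ and its derivatives generate a field of finite transcendence degree over $\C$. The latter condition, with partial derivatives, is the definition in several variables. H\"older's theorem \cite{Ho} states that $\Gamma$ is not differentially algebraic.

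\begin{prop}\label{limit}
Let $G_R(s)=-R\,\frac{\partial\rho_\sg}{\partial x_d}(0,\ldots,0,R,s)$. There is a nonzero polynomial $q$ of degree at most $d-1$ such that, as $R\to+\infty$,
$$
G_R(s)\longrightarrow G(s):=\sum_{b=1}^\infty\frac{q(b)}{(b+s)^{D}}
$$
locally uniformly on $\re s>0$. The function $G$ is not differentially algebraic.
\end{prop}

\begin{proof}
Differentiating \eqref{rho} and then using \eqref{fix}, we find
\begin{equation}\label{GR}
G_R(s)=DR\int\frac{y_d\,d\nu_\sg(y)}{(1+Ry_{d-1}+sy_d)^{D+1}}
=\sum_{a\in\cA(\sg)}DR\int\frac{d\nu_{a\sg}(y)}{(\ell_a(y)+Ry_d+s)^{D+1}} .
\end{equation}
For $z>0$, Fubini's theorem gives
$$
DR\int\frac{d\nu_{a\sg}(y)}{(z+Ry_d)^{D+1}}=D(D+1)\int_0^\infty\frac{R\,\nu_{a\sg}\{y_d\le t/R\}}{(z+t)^{D+2}}\,dt .
$$
By Lemma \ref{tail}, this is at most $Cz^{-D}$, and it tends to $\kappa_{a\sg}z^{-D}$ as $R\to\infty$.

On $K$ we have $a_d\le\ell_a(y)\le a_d+da_dy_d$. So for real $s>0$, the term of \eqref{GR} with index $a$ tends to $\kappa_{a\sg}(a_d+s)^{-D}$. For $\re s>0$ its modulus is at most $Ca_d^{-D}$. By \eqref{summable} and Vitali's theorem, $G_R$ converges locally uniformly to $\sum_bq(b)(b+s)^{-D}$, where
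$$
q(b)=\sum_{a\in\cA(\sg),\ a_d=b}\kappa_{a\sg}>0 .
$$
Consider a pattern with exactly $j$ distinct values strictly between $0$ and $a_d$, so that $j\le d-1$. There are $\binom{b-1}j$ digits with this pattern and with $a_d=b$. By Observation \ref{markov}, $q$ is therefore a polynomial of degree at most $d-1$.

Let $\psi=\Gamma'/\Gamma$. For $n\ge2$ we have $\sum_{b\ge1}(b+s)^{-n}=(-1)^n\psi^{(n-1)}(s+1)/(n-1)!$. Expanding $q(b)$ in powers of $b+s$, we obtain
$$
G(s)=\sum_{j=0}^{d-1}\frac{(-1)^{D-j}\,q^{(j)}(-s)}{j!\,(d-j)!}\ \psi^{(d-j)}(s+1).
$$
This is a linear differential equation for $\psi(s+1)$ with nonzero leading coefficient. If $G$ were differentially algebraic, then $s$ and all the derivatives of $G(s)$ and $\psi(s+1)$ would generate a field of finite transcendence degree. The same would hold after adjoining $\Gamma(s+1)$, contrary to H\"older's theorem.
\end{proof}

\begin{thm}[Differential transcendence of the density]\label{hyper}
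Let $d\ge2$ and $\sg\in\Sigma$. For all $(x,u)\in\Pi\times\R^d$ outside a countable union of proper real-analytic subsets, the function $f_{x,u}$ satisfies no algebraic differential equation. In particular, $\rho$ is not differentially algebraic on any nonempty open subset of $X$.
\end{thm}

\begin{proof}
For an analytic function $h$ of one variable, let $W_n[h]$ be the Wronskian of the list of all monomials of degree at most $n$ in $h,h',\ldots,h^{(n)}$. Analytic functions are linearly dependent exactly when their Wronskian vanishes identically. So $h$ is differentially algebraic if and only if $W_n[h]\equiv0$ for some $n$.

The function $w_n(x,u)=W_n[f_{x,u}'](0)$ is real-analytic on the connected set $\Pi\times\R^d$. If $f_{x,u}$ is differentially algebraic, then so is $f'_{x,u}$, and $w_n(x,u)=0$ for some $n$. It thus suffices to prove that no $w_n$ vanishes identically.

Suppose that $w_n\equiv0$. Since $W_n[f'_{x,u}](s)=w_n(x+su,u)$, we get $W_n[f'_{x,u}]\equiv0$ for all $(x,u)$. Multiplying $h$ by a constant multiplies $W_n[h]$ by a constant, so $W_n[G_R]\equiv0$ for every $R>0$. Passing to the limit gives $W_n[G]\equiv0$, which contradicts Proposition \ref{limit}.

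Finally, suppose $\rho_\sg$ were differentially algebraic on an open set. Then for each $u$ the derivatives $\partial_u^j\rho_\sg$, $j\ge0$, would be algebraically dependent over $\C$ there. So $f_{x,u}$ would be differentially algebraic for an open set of pairs $(x,u)$, which we have just excluded.
\end{proof}

\section{Natural Boundaries and Linear Equations}\label{natural}

The next lemma turns heavy flags into singularities.

\begin{lem}\label{blow}
Let $x^0\in\Pi$, let $(y^*,\bar x^*)$ be a flag heavy for $\nu_\sg$, and put $x(s)=x^0+s(x^*-x^0)$. Let $P(x,y)$ be a polynomial in $y$ whose coefficients are real-valued analytic functions of $x\in\R^d$. Assume that $P(x,y)\ge0$ whenever $1+x\cdot y=0$, and that $P(x^*,y^*)>0$. Then for every integer $N\ge1$ the function
$$
\Phi(s)=\int\frac{P(x(s),y)}{(1+x(s)\cdot y)^N}\,d\nu_\sg(y)
$$
is unbounded as $s\to1$ in the upper half-plane.
\end{lem}

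\begin{proof}
Suppose it is bounded. Put $u=x^*-x^0$, and choose $c>0$ with $1+x^0\cdot y\ge2c$ on $K$. Choose $r\in(0,1)$ so that the coefficients of $P(x(s),y)$ are holomorphic for $|s-1|\le3r$. Let
$$
S=\{y\in K:|1+x^*\cdot y|\le cr\}.
$$
The integral over $K\setminus S$ is bounded near $s=1$. On $S$ we have $u\cdot y\le-c$ and
\begin{equation}\label{tau}
1+x(s)\cdot y=(u\cdot y)(s-\tau(y)),\qquad |\tau(y)-1|\le c^{-1}|1+x^*\cdot y|\le r,
\end{equation}
where $\tau(y)=1-(1+x^*\cdot y)/(u\cdot y)$. Taylor expansion at $s=\tau(y)$ gives, uniformly for $y\in S$ and $|s-1|\le r$,
$$
\frac{P(x(s),y)}{|u\cdot y|^N(s-\tau(y))^N}=\sum_{l=1}^N\frac{R_l(y)}{(s-\tau(y))^l}+O(1).
$$
The functions $R_l$ are real and continuous on $S$. Moreover $R_N(y)=P(x(\tau(y)),y)/|u\cdot y|^N$ is nonnegative, and it is positive at $y^*$.

Hence $\sum_l\int_SR_l\,(s-\tau)^{-l}d\nu_\sg$ is bounded on an upper half-disc centered at $1$. This function is the derivative of order $N-1$ of
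$$
\Psi(s)=\gamma_N\int_S\frac{R_N}{s-\tau}\,d\nu_\sg+\sum_{l<N}\gamma_l\int_SR_l\,(s-\tau)^{N-1-l}\log(s-\tau)\,d\nu_\sg ,
$$
for suitable nonzero real constants $\gamma_l$. So $\Psi$ is bounded on the half-disc. The terms with $l<N-1$ are bounded, and the term with $l=N-1$ has bounded imaginary part. Taking imaginary parts at $s=1+i\e$, we conclude that
$$
\frac1{2\e}\int_{S\cap\{|\tau-1|\le\e\}}R_N\,d\nu_\sg\ \le\ \int_S\frac{\e\,R_N}{(1-\tau)^2+\e^2}\,d\nu_\sg=O(1)
$$
as $\e\to0$. By \eqref{tau}, the domain of the first integral contains $\{y\in K:|1+x^*\cdot y|\le c\e\}$. Since $R_N$ is bounded below by a positive constant near $y^*$, the flag is not heavy. This is a contradiction.
\end{proof}

For $x\in\Pi$ and $u\ne0$, let $I_{x,u}=\{s\in\R:x+su\in\Pi\}$. As $\Pi$ is convex and contains no line, $\R\setminus I_{x,u}$ consists of one or two closed half-lines. Formula \eqref{line} defines $f_{x,u}$ as a holomorphic function on the slit plane $(\C\setminus\R)\cup I_{x,u}$.

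\begin{thm}[Natural boundary]\label{boundary}
Let $d\ge2$, $\sg\in\Sigma$ and $x\in\Pi$. For almost every $u\in\R^d$, the function $f_{x,u}$ cannot be continued analytically, from either half-plane, across any point of $\R\setminus I_{x,u}$.
\end{thm}

\begin{proof}
The function $f_{x,u}$ commutes with complex conjugation, so the two half-planes play the same role. Fix a rational $s_0\ne0$, and let $U$ be the open set of $u\in\R^d$ for which $x+s_0u$ lies outside the closure of $\Pi$. The Taylor coefficients of $f_{x,u}$ at $s_0+i$ are
$$
c_n(u)=\binom{-D}{n}\int\frac{(u\cdot y)^n\,d\nu_\sg(y)}{(1+x\cdot y+(s_0+i)\,u\cdot y)^{D+n}} .
$$
For real $u$ the denominator does not vanish on $K$. So all the $c_n$ are holomorphic in one complex neighborhood of $\R^d$, where the functions $\frac1n\log|c_n|$ are locally uniformly bounded above. Put $v=\limsup_n\frac1n\log|c_n|$.

For real $u$, the radius of convergence $e^{-v(u)}$ is at least $1$. It equals $1$ exactly when $f_{x,u}$ has no continuation from above across $s_0$. If $x+s_0u$ is a heavy point, then $v(u)=0$ by Lemma \ref{blow} with $P=1$ and $N=D$. Such $u$ are dense in $U$ by Corollary \ref{points}. Hence the upper semicontinuous regularization $v^*$ is nonnegative on $U$.

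By the theorem of Bedford and Taylor \cite{BT}, the upper limit of a sequence of plurisubharmonic functions which is locally uniformly bounded above agrees with its regularization outside a pluripolar set. A pluripolar subset of $\C^d$ meets $\R^d$ in a Lebesgue null set. So $v(u)=0$ for almost every $u\in U$.

Letting $s_0$ vary, we find that for almost every $u$, all rational interior points of $\R\setminus I_{x,u}$ are singular. The set of singular points is closed, and the theorem follows.
\end{proof}

We can now state the answer to the problem of the Introduction. Let $\mathcal E$ be the smallest class of analytic germs in one variable which contains the germs of all meromorphic functions on $\C$ and is closed under arithmetic operations, composition, differentiation, integration, and the solution of algebraic equations and of linear differential equations. By Khovanskii's closure theorem \cite[Chapter 5]{Kh}, the analytic continuations of a germ in $\mathcal E$ have altogether at most countably many singular points. Theorems \ref{hyper} and \ref{boundary} therefore give the following.

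\begin{cor}[No Gauss formula]\label{noformula}
Let $d\ge2$. For almost every $x\in X$ and almost every direction $u$, the germ at $0$ of $s\mapsto\rho(x+su)$ is neither differentially algebraic nor in $\mathcal E$.
\end{cor}

These results do not by themselves prevent $\rho$ from satisfying a single partial differential equation. In the linear case we exclude this too, using the full strength of Theorem \ref{dense}.

\begin{thm}[No linear equation]\label{pde}
Let $d\ge2$, and let $L=\sum_{|\alpha|\le n}c_\alpha(x)\partial^\alpha$, where the $c_\alpha$ are analytic on $\R^d$. Suppose that on some nonempty open subset of $\Pi$, the function $L\rho_\sg$ agrees with a function $h$ analytic on $\R^d$. Then $L=0$.
\end{thm}

\begin{proof}
Taking real and imaginary parts, we may assume that all the functions are real. Suppose that $L\ne0$ has order $n$, and let $p(x,y)=\sum_{|\alpha|=n}c_\alpha(x)y^\alpha$. By analyticity, $L^2\rho_\sg=Lh$ on $\Pi$. Differentiation under the integral sign gives
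$$
L^2\rho_\sg(x)=\int\frac{P(x,y)}{(1+x\cdot y)^{D+2n}}\,d\nu_\sg(y).
$$
Here $P$ is a polynomial in $y$ with coefficients analytic on $\R^d$, and
$$
P(x,y)=\frac{(d+2n)!}{d!}\,p(x,y)^2\quad\text{whenever }1+x\cdot y=0 .
$$

Let $(y^*,\bar x^*)$ be heavy for $\nu_\sg$, and put $x(s)=sx^*$. Note that $0\in\Pi$. The integral above, evaluated at $x(s)$, equals $(Lh)(x(s))$ for $s$ near $0$. By analytic continuation the same holds in a thin rectangle above the segment $[0,2]$. So the integral is bounded as $s\to1$ from above, and Lemma \ref{blow} gives $p(x^*,y^*)=0$. By Theorem \ref{dense} and continuity,
$$
p(x,y)=0\quad\text{whenever }y\in Y_\sg\text{ and }x\cdot y=-1 .
$$

Fix $x_1,\ldots,x_{d-1}$. For $y$ in a small ball around $p_1=(0,\ldots,0,1)$, solve $x\cdot y=-1$ for $x_d$. Then $p(x,y)$ becomes an analytic function of $y$ which vanishes on $Y_\sg$, so it is zero by Proposition \ref{large}. Thus $p$ vanishes on an open subset of the hypersurface $x\cdot y=-1$. Being homogeneous in $y$, it vanishes on an open subset of $\R^d\times\R^d$, hence everywhere. This contradicts the choice of $n$.
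\end{proof}

\section{Periodic Expansions and Galois' Theorem}\label{galois}

For $d=1$, Galois' theorem says that a quadratic irrational $x\in(0,1)$ is periodic under $T$ if and only if its conjugate is less than $-1$. So pure periodicity is an open condition on $x$ and its conjugate. We show that for $d\ge2$ no nonempty open condition is even sufficient.

Let $E\subset\R$ be a number field of degree $D$. Call $x\in E^d\cap X$ a \emph{basis point} if the coordinates of $\bar x$ form a basis of $E$ over $\Q$. We embed $E^d$ densely in $(E\otimes\R)^d$, by listing $x$ together with its conjugates. Basis points are dense in the open subset of $(E\otimes\R)^d$ where the component of the given embedding lies in $X$.

\begin{thm}\label{periodic}
Let $d\ge2$ and $n\ge0$. The basis points $x$ for which $T^n(x)$ is periodic form a nowhere dense subset of $(E\otimes\R)^d$.
\end{thm}

\begin{proof}
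A basis point $x$ lies in $X_0$. Let $\eta(x)\in E^D$ be the basis dual to $\bar x$ for the trace form, and let $y(x)\in\PP^d$ be its class. Duality means that $\bar x\cdot\eta(x)=1$, and that $\bar x'\cdot\eta(x)=0$ for each of the other $d$ conjugates $x'$ of $x$. Since $\overline{T(x)}$ is an $E$-multiple of $M_{a(x)}^{-1}\bar x$, we have
$$
F(x,y(x))=\big(T(x),y(T(x))\big).
$$
If $T^n(x)$ is periodic, then $F^n(x,y(x))$ is periodic too. By Observation \ref{attract}(b), its second coordinate lies in $Y$. Hence $(x,y(x))$ belongs to
$$
N=\bigcup_wC_w\times g_w^{-1}(Y),
$$
where $w$ runs over the words of length $n$, and $C_w$ is the interior of the set of points whose first $n$ digits form $w$. The sets $C_w$ are disjoint and open, and their union is dense in $X$. By Theorem \ref{null}, the compact set $Y$ is nowhere dense. So $N$ is nowhere dense in $\R^d\times\PP^d$.

The point $y(x)$ is the equation of the affine hyperplane of $\R^d$ whose complexification passes through the other $d$ conjugates of $x$. This description makes sense on an open dense subset of $(E\otimes\R)^d$, and there $x\mapsto(x,y(x))$ is continuous. It is also open, because we can keep the first component fixed and move all the others by a real affine map, and the affine group acts transitively on affine hyperplanes. The preimage of the nowhere dense set $N$ under a continuous open map is nowhere dense.
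\end{proof}

\end{document}
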